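\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\T}{\mathcal T}
\newcommand{\X}{\mathcal X}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\qtq}[1]{\quad\text{#1}\quad}
\let\Re=\undefined\DeclareMathOperator{\Re}{Re}
\let\Im=\undefined\DeclareMathOperator{\Im}{Im}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Range}{Range}
\numberwithin{equation}{section}

\begin{document}

\title[Soliton resolution beyond $L^2(\R)$]{Soliton resolution for the Benjamin--Ono equation beyond $L^2(\R)$}
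\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove soliton resolution for solutions of the Benjamin--Ono equation with infinite mass. Suppose the initial data is a smooth stationary mixing random field damped by $\langle x\rangle^{-\alpha}$, where $\alpha>0$ may be arbitrarily small. Then almost surely the solution stays bounded and resolves, uniformly on the line, into the solitons prescribed by its Lax operator. The same holds for almost every smooth function with this decay, in the sense of prevalence. Exceptional data cannot be avoided: for every $\alpha<\frac12$, a Baire generic solution is unbounded in time and so does not resolve into solitons.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We study the long-time behavior of real-valued solutions of infinite mass to the Benjamin--Ono equation
\begin{equation}\label{BO}\tag{BO}
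\partial_t u = H\partial_x^2 u - 2u\partial_x u ,
\end{equation}
in which $H$ is the Hilbert transform. The equation originates in the theory of long internal waves in deep water \cite{Benjamin,DA,Ono}. Its solitons are $Q_\la(x-c+2\la t)$, where
\[
Q_\la(x)=\frac{4|\la|}{1+4\la^2x^2},\qquad \la<0 .
\]
They travel to the right, while small waves disperse to the left. The solitons contained in a wave $u$ are labeled by the negative eigenvalues of the Lax operator
\[
L_uf=-i\partial_xf-\Pi(uf),
\]
which acts on the Hardy space $L^2_+(\R)$. Here $\Pi$ is the Cauchy--Szeg\H{o} projection.

The soliton resolution conjecture predicts that these solitons separate and that everything else disperses. Near multisolitons, asymptotic stability in the energy space is due to Kenig and Martel \cite{KM}. G\'erard's explicit formula \cite{Gerard} opened the way to large data. Gassot, G\'erard, and Miller \cite{GGM} used it to prove the conjecture for localized data, and Gassot and G\'erard \cite{GG} treated infinite-order multisolitons. Badreddine, Killip, and Vi\c{s}an \cite{BKV} removed all spatial weights. They showed that along any spacetime ray, an $L^2(\R)$ solution converges locally to zero or to a soliton, and they deduced the asymptotic stability of multisolitons in $L^2(\R)$. Pan and Tian \cite{PT} excluded singular continuous spectrum in $H^s(\R)$ for $s>-\frac12$ and proved resolution in weighted spaces of this regularity. Most recently, Frank and Read \cite{FR} constructed the scattering transform on $L^2(\R)$ and proved resolution for all data in $H^s(\R)$, $s\geq0$.

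All of these results require square integrability at spatial infinity. The dynamics itself does not. Let $C_b^\infty$ denote the space of real-valued functions that are bounded together with all their derivatives.

\begin{theorem}[Global well-posedness, \cite{Wang}]\label{T:Wang}
For each $u_0\in C_b^\infty$, equation \eqref{BO} has a unique solution $u\in C^\infty(\R;C_b^\infty)$ with $u(0)=u_0$. For each $t$, the map $u_0\mapsto u(t)$ sends bounded subsets of $C_b^\infty$ to bounded sets, and on such subsets it is continuous in the topology of $C^\infty_{\mathrm{loc}}$.
\end{theorem}

It is therefore natural to ask how much decay soliton resolution really needs. When $u_0\in C_b^\infty\cap L^p$ for some $p<\infty$, the negative spectrum of $L_{u_0}$ consists of simple eigenvalues $\la_1<\la_2<\cdots$, which can accumulate only at zero; see Proposition~\ref{P:simple}. If there are exactly $N\geq 0$ of them, we put $\la_{N+1}=0$.

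\begin{defi}\label{D:res}
The solution with initial data $u_0\in C_b^\infty\cap L^p$ \emph{resolves into solitons} as $t\to+\infty$ if $\{u(t):t\geq0\}$ is bounded in $C_b^\infty$ and there are centers $x_j(t)=-2\la_jt+o(t)$ such that
\begin{equation}\label{res}
\limsup_{t\to+\infty}\ \Bigl\|u(t)-\sum_{j=1}^NQ_{\la_j}\bigl(\cdot-x_j(t)\bigr)\Bigr\|_{L^\infty(\R)}\leq 4|\la_{N+1}|
\end{equation}
for every finite $N\geq0$ not exceeding the number of negative eigenvalues. The definition for $t\to-\infty$ is analogous.
\end{defi}

The right-hand side of \eqref{res} is the height of the first omitted soliton. It vanishes if no soliton is omitted, and it tends to zero as $N\to\infty$ if there are infinitely many. By interpolation, all derivatives of the remainder become small too.

Our first result concerns random decaying data, of the kind studied for Schr\"odinger operators in \cite{KLS,KU}. We call a smooth real-valued random function $\eta$ a \emph{stationary mixing field} if:
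\begin{enumerate}
\item its law is invariant under integer translations;
\item $\mathbb E\,\|\eta\|^q_{C^k([0,1])}<\infty$ for all $k$ and $q$;
\item for every $N$ we have $|\PP(A\cap B)-\PP(A)\PP(B)|\lesssim_N R^{-N}$, whenever $R\geq1$ and the events $A$ and $B$ are determined by $\eta$ on $(-\infty,x]$ and on $[x+R,\infty)$, respectively.
\end{enumerate}
An example is $\sum_n\xi_n\phi(x-n)$, with $\phi\in C_c^\infty$ and with $\xi_n$ independent standard Gaussians or independent random signs.

\begin{theorem}[Almost sure soliton resolution]\label{T:random}
Let $0<\alpha\leq\frac12$ and let $\eta$ be a stationary mixing field. Almost surely, for every $w\in C_b^\infty$ with $|w(x)|\lesssim\langle x\rangle^{-1}$, the solution to \eqref{BO} with initial data
\[
u_0(x)=w(x)+\langle x\rangle^{-\alpha}\eta(x)
\]
resolves into solitons as $t\to\pm\infty$.
\end{theorem}

There is no smallness assumption. When the random part is small, we obtain the asymptotic stability of multisolitons under perturbations of infinite mass. Indeed, let $w$ be an $N$-soliton profile, so that $L_w$ has exactly $N$ negative eigenvalues $\la_1^0<\dots<\la_N^0$; see \cite{Sun}. If $\delta:=\|u_0-w\|_{L^\infty}<|\la_N^0|$, the min-max principle gives $|\la_j-\la_j^0|\leq\delta$ for $j\leq N$, and $|\la_{N+1}|\leq\delta$. Thus $N$ solitons with nearby parameters emerge, and the rest of the solution is asymptotically bounded by $4\delta$ on the whole line.

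Our second result shows that the conclusion is typical of slowly decaying data, but not universal. Let $\X_\alpha$ be the Fr\'echet space of those $u\in C_b^\infty$ for which $\langle x\rangle^\alpha\partial^ku\to0$ at infinity for every $k$, with seminorms $\|\langle x\rangle^\alpha\partial^ku\|_{L^\infty}$. Following \cite{Christensen,HSY}, a Borel set $\mathcal G\subset\X_\alpha$ is \emph{prevalent} if there is a compactly supported probability measure that gives full measure to every translate of $\mathcal G$. In finite dimensions, this is equivalent to having full Lebesgue measure.

\begin{theorem}\label{T:dich}\leavevmode\\
{\upshape(i)} If $0<\alpha\leq\frac12$, then for a prevalent set of $u_0\in\X_\alpha$ the solution resolves into solitons as $t\to\pm\infty$.\\
{\upshape(ii)} If $0<\alpha<\frac12$, then for a dense $G_\delta$ set of $u_0\in\X_\alpha$,
\[
\limsup_{t\to\pm\infty}\|u(t)\|_{L^\infty}=\infty .
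\]
In particular, these solutions do not resolve into solitons.
\end{theorem}

For $\alpha>\frac12$ we have $\X_\alpha\subset H^\infty(\R)$, and every solution resolves by \cite[Theorem~B]{FR}. Thus $\frac12$ is the critical decay exponent for the resolution of \emph{all} solutions, while any positive exponent suffices for \emph{almost all}. We do not decide whether every solution resolves at the endpoint $\alpha=\frac12$. Nor do we refine the $o(t)$ term in the centers or describe the radiation beyond its decay.

The $L^2(\R)$ theory identifies the components of the solution and checks that they exhaust its mass. This is not possible here. Moreover, the radiation that can reach a given point at time $t$ has mass of order $t^{1-2\alpha}$, and Theorem~\ref{T:dich}(ii) shows that it may focus. We must rule this out at all large times and at all positions simultaneously. We now outline how this is done.

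Section~\ref{S:2} fixes notation. In Section~\ref{S:3} we prove a rigidity theorem, which recognizes solitons among bounded potentials through the spectral measures of $L_u$ in the reproducing kernels of $L^2_+(\R)$. Combining rigidity with compactness is in the spirit of \cite{KM} and of Remling's theory of reflectionless limits \cite{Remling}.

In Section~\ref{S:4} we extend the generalized explicit formula of \cite{BKV,GGM} to $C_b^\infty$. It expresses these spectral measures at time $t$ through a linear equation whose coefficient is $u_0$.

Section~\ref{S:5} is the core of the paper. Waves of frequency $\la$ that arrive at $x_0$ at time $t$ start near $x_0+2t\la$. We cut the initial line into blocks, and call a block good if, in isolation, it sends little radiation to $x_0$. Each good block yields an identity and an inequality for the spectral measure of the \emph{full} solution, whatever the data is elsewhere. The inequality then shows that any bounded number of bad blocks is harmless. The outcome is a deterministic criterion for soliton resolution, Theorem~\ref{T:crit}.

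In Section~\ref{S:6} we verify this criterion almost surely. Spectral averaging, in the tradition of \cite{AM,SW}, shows that a block is bad with probability $O(t^{-c})$. This is too weak for a union bound. However, as in multiscale analysis \cite{vDK}, the probability that many blocks are bad is smaller than any prescribed power of $t$.

Finally, Section~\ref{S:7} proves Theorem~\ref{T:dich}(ii) by focusing a chirp. This is a long-time version of the mechanism behind dispersive blowup \cite{BS}.

\section{Notations and preliminaries}\label{S:2}

We use the unitary Fourier transform $\widehat f(\xi)=(2\pi)^{-1/2}\int e^{-ix\xi}f(x)\,dx$, the inner product $\langle f,g\rangle=\int\bar fg$, and $D=-i\partial_x$. The spaces $L^2_\pm$ consist of the $L^2$ functions with Fourier support in $\pm[0,\infty)$. The projections onto them are $\Pi=\frac12(1+iH)$ and $\Pi_-=1-\Pi$. Note that $\int fg=0$ if $f,g\in L^2_+$ or if $f,g\in L^2_-$. We write $T_vf=\Pi(vf)$, so that $L_v=D-T_v$.

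For $z\in\C_+$ we always write $y=\Im z$, and we put
\[
k_z(x)=\frac1{x-\bar z},\qtq{so that}\langle k_z,f\rangle=2\pi if(z)\qtq{and}\|k_z\|_{L^2}^2=\frac\pi y .
\]
The operators $S_rf=\Pi(e^{-irx}f)$, $r\geq0$, form a contraction semigroup $e^{-irX}$ on $L^2_+$, where $\widehat{Xf}=i\partial_\xi\widehat f$ on $(0,\infty)$. We have $S_r^*=e^{irx}$, $S_rk_z=e^{-ir\bar z}k_z$, and
\begin{equation}\label{comm}
[S_r,L_v]=rS_r-S_rT_v1_{[0,r]}(D).
\end{equation}

The operator $X-2tD$ is defined as $e^{-itD^2}Xe^{itD^2}$. For $g$ in its domain,
\[
(X-2tD)g=(x-2tD)g-\tfrac i{2\pi}I_+(g),\qtq{where}I_+(g)=\sqrt{2\pi}\,\widehat g(0+).
\]
By bounded perturbation of the generator of a contraction semigroup, if $q\in L^\infty$ and $\Im q\leq-c<0$, then $X-2tD+T_q$ has an inverse $\mathcal R$, and
\begin{equation}\label{diss}
\|\mathcal R\|\leq c^{-1},\qquad \Im\langle f,\mathcal Rf\rangle\geq\int|\Im q|\,|\mathcal Rf|^2\,dx .
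\end{equation}

\begin{lemma}\label{L:energy}
Let $v\in L^\infty$ be real, $t\in\R$, $\zeta,\kappa\in\C$, and $f,g\in L^2_+$. If $(x-\zeta-2tL_v)g=\kappa+f$ in the sense of distributions, then
\[
\Im\zeta\,\|g\|_{L^2}^2+\pi|\kappa|^2=-\Im\langle g,f\rangle .
\]
\end{lemma}

\begin{proof}
The equation says that $\widehat g$ is locally absolutely continuous on $[0,\infty)$, with
\begin{equation}\label{ODE}
i\widehat g\,'=(\zeta+2t\xi)\widehat g-2t\,\widehat{vg}+\widehat f\qtq{and}i\widehat g(0+)=\sqrt{2\pi}\,\kappa .
\end{equation}
Hence $(|\widehat g|^2)'=2\Im\bigl[\,\overline{\widehat g}\,(\zeta\widehat g-2t\widehat{vg}+\widehat f\,)\bigr]$ is integrable, and so $|\widehat g|\to0$ at infinity. Now integrate, noting that $\langle g,vg\rangle$ is real.
\end{proof}

We will also use a local form of Kolmogorov's inequality.

\begin{lemma}\label{L:Kol}
Let $\ell\geq1$, and let $m$ be holomorphic near $\{|s|\leq4\ell,\ \Im s\leq0\}$, with $\Im m\geq0$ on this set. Then
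\[
\int_{-2\ell}^{2\ell}|m(s)|^{1/2}\,ds\lesssim\ell\,|m(-i\ell)|^{1/2}.
\]
If $m$ is also holomorphic with $\Im m\geq0$ on $\{|s|<4\ell,\ \Im s<\frac12\}$, then the same bound holds for the sum of $|m(s)|^{1/2}$ over the integers $0\leq s\leq\ell$.
\end{lemma}

\begin{proof}
The nonnegative harmonic function $\Re\sqrt{-im}$ is comparable to $|m|^{1/2}$. Harmonic measure for the half-disk, viewed from $-i\ell$, has density $\gtrsim\ell^{-1}$ on $[-2\ell,2\ell]$. This gives the first claim. The second then follows from Harnack's inequality.
\end{proof}

\section{The Lax operator and its properties}\label{S:3}

For $v\in C_b^\infty$, the operator $L_v$ is selfadjoint on $H^1_+=H^1\cap L^2_+$, and $L_v\geq-\|v\|_{L^\infty}$. If $v_n\to v$ boundedly and locally uniformly, then $T_{v_n}\to T_v$ strongly, and so $L_{v_n}\to L_v$ in the strong resolvent sense. We write $\mu_{v,z}$ for the spectral measure of $L_v$ in the unit vector $k_z/\|k_z\|_{L^2}$.

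We begin by extending an identity of Wu \cite{Wu}. The use of the shifts $S_r$ follows \cite{BKV25}.

\begin{prop}\label{P:simple}
If $v\in C_b^\infty\cap L^p$ with $p<\infty$, then the negative spectrum of $L_v$ consists of simple eigenvalues, which can accumulate only at zero.
\end{prop}

\begin{proof}
As $v$ vanishes at infinity, $T_v$ is relatively compact and the essential spectrum is $[0,\infty)$. Suppose $L_vf=\la f$ with $\la<0$, so that $f=(D-\la)^{-1}\Pi(vf)$. The multiplier $(D-\la)^{-1}\Pi$ is bounded on $L^q$ for $1<q<\infty$. Thus if $f\in L^q$ and $\frac1{q_1}:=\frac1q+\frac1p<1$, then $f\in L^{q_1}$. After finitely many steps we obtain $vf\in L^1$. Consequently $\widehat{vf}$ is continuous, and it equals $(\xi-\la)\widehat f$ for $\xi\geq0$. By \eqref{comm},
\[
0=\langle f,[S_r,L_v]f\rangle=r\langle f,S_rf\rangle-\int_0^r\overline{\widehat{vf}(\xi-r)}\,\widehat f(\xi)\,d\xi .
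\]
Dividing by $r$ and letting $r\to0$ gives $\|f\|_{L^2}^2=|\la|\,|\widehat f(0+)|^2$. Hence $f\mapsto\widehat f(0+)$ is injective on the eigenspace.
\end{proof}

The moments of $\mu_{v,z}$ control the potential. The next lemma is the analogue on the line of an argument in \cite[\S3]{Wang}.

\begin{lemma}\label{L:recover}
For each $k$ there is a constant $C_k$ such that every $v\in C_b^\infty$ satisfies
\[
\|v\|_{C^k}\leq C_k\Bigl(1+\sup_{\Im z=1}\|L_v^{k+2}k_z\|_{L^2}\Bigr)^{C_k}.
\]
\end{lemma}

\begin{proof}
If also $v\in L^2$ and $v_+=\Pi v$, then $T_vk_z=(v_++\overline{v_+(z)})k_z$. Therefore
\[
v=2\Re\frac{T_vk_z}{k_z}-\frac{\langle k_z,T_vk_z\rangle}{\|k_z\|_{L^2}^2},
\]
and this extends to all $v\in C_b^\infty$ by truncation. So the uniformly local Sobolev norms of $v$ obey $\|v\|_{H^j_{\rm ul}}\lesssim_j1+\sup_{\Im z=1}\|L_vk_z\|_{H^j}$. On the other hand, $D=L_v+T_v$ and the Gagliardo--Nirenberg inequality give, for smooth $g\in L^2_+$,
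\begin{align*}
\|g\|_{H^1}&\lesssim\|L_vg\|_{L^2}+\bigl(1+\|v\|^2_{L^2_{\rm ul}}\bigr)\|g\|_{L^2},\\
\|g\|_{H^{j+1}}&\lesssim_j\|L_vg\|_{H^j}+\bigl(1+\|v\|_{H^j_{\rm ul}}\bigr)\|g\|_{H^j}\qquad(j\geq1).
\end{align*}
By induction on $j$, the norms $\|L_v^mk_z\|_{H^j}$ with $m+j\leq k+2$ are bounded by a polynomial in $\sup_{\Im z=1}\|L_v^{k+2}k_z\|_{L^2}$. Hence so is $\|v\|_{H^{k+1}_{\rm ul}}$.
\end{proof}

For $v=0$, the measure $\mu_{v,z}$ is $2ye^{-2y\la}\,d\la$ on $(0,\infty)$. We now show that solitons are singled out by this exponential law. Inner functions enter as they do in the study of multisolitons in \cite{GG,PT,Sun}, but no decay is assumed here.

\begin{theorem}[Rigidity]\label{T:rigid}
Let $v\in C_b^\infty$, and suppose that the negative spectral subspace of $L_v$ has dimension at most one. Suppose also that
\begin{equation}\label{free}
\int\Bigl(\phi-\frac{\phi'}{2y}\Bigr)d\mu_{v,z}=0\qtq{whenever}\phi\in C_c^\infty((0,\infty))\qtq{and}1<y<2 .
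\end{equation}
Then either $v=0$, or $v=Q_\la(\cdot-c)$ for some $\la<0$ and $c\in\R$. In the latter case, $\la$ is an eigenvalue of $L_v$, with eigenfunction $(x-c+\frac i{2|\la|})^{-1}$.
\end{theorem}

\begin{proof}
By \eqref{free}, the restriction of $\mu_{v,z}$ to $(0,\infty)$ is a multiple of $e^{-2y\la}\,d\la$. Let $\phi$ be a bounded Borel function that vanishes on $(-\infty,0]$, and let $r>0$. Then
\[
\langle k_z,S_r^*\phi(L_v)S_rk_z\rangle=e^{-2ry}\langle k_z,\phi(L_v)k_z\rangle=\langle k_z,\phi(L_v-r)k_z\rangle .
\]
For a bounded operator $A$, the function $\langle k_z,Ak_{z'}\rangle$ is holomorphic in $z$ and antiholomorphic in $z'$. So $A$ is determined by the values on an open part of the diagonal, and we conclude that
\[
S_r^*\phi(L_v)S_r=\phi(L_v-r).
\]

Let $\mathcal H=\Range1_{(0,\infty)}(L_v)$, which is nonzero. As $S_rS_r^*=1$, we find that
\begin{equation}\label{shift}
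e^{irx}\mathcal H=\Range1_{(r,\infty)}(L_v)
\end{equation}
and that $L_ve^{irx}f=e^{irx}(L_v+r)f$ for $f\in\mathcal H\cap H^1$. The last identity says that $\Pi(e^{irx}\Pi_-(vf))=0$. Since $r$ is arbitrary, $\Pi_-(vf)=0$.

Thus $L_v$ agrees on $\mathcal H\cap H^1$ with the operator $D-v=\Theta D\bar\Theta$ on $L^2(\R)$, where $\Theta(x)=\exp(i\int_0^xv)$. The resolvents then agree on $\mathcal H$, so $\bar\Theta\mathcal H$ reduces $D$. It therefore equals $\Range1_E(D)$ for a measurable set $E\subset(0,\infty)$. By \eqref{shift}, we have $E+r=E\cap(r,\infty)$ up to null sets, for every $r>0$. Hence $E=(0,\infty)$, that is, $\Theta L^2_+=\mathcal H\subset L^2_+$. In particular, $\Theta$ is an inner function.

If $0\neq f\in H^1_+$ is orthogonal to $\mathcal H$, then $\bar\Theta f\in L^2_-$, and so
\begin{equation}\label{neg}
\langle f,L_vf\rangle=\langle\bar\Theta f,D\bar\Theta f\rangle<0 .
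\end{equation}
Thus $L_v$ has no kernel, and $L^2_+\ominus\Theta L^2_+$ is its negative spectral subspace. This space has dimension at most one. So $\Theta$ is constant, or it is a constant multiple of $\frac{x-p}{x-\bar p}$ for some $p=c+\frac i{2|\la|}\in\C_+$ with $\la<0$. Correspondingly, $v=-i\Theta'/\Theta$ is zero or $Q_\la(\cdot-c)$. In the second case the subspace is spanned by $k_p$, and \eqref{neg} shows that the eigenvalue is $\la$.
\end{proof}

\section{The explicit formula}\label{S:4}

We recall from \cite[Proposition~3.9, Lemma~4.1, Proposition~4.3]{BKV} the following form of G\'erard's formula. For $u_0\in L^2(\R)$ there are unitary operators $U(t)$ on $L^2_+$ such that
\begin{equation}\label{U}
L_{u(t)}U(t)=U(t)L_{u_0},\qquad XU(t)=U(t)(X-2tL_{u_0}),\qquad \Pi u(t)=U(t)\Pi u_0,
\end{equation}
and, for all $f\in L^2_+$ and $z\in\C_+$,
\begin{equation}\label{EF}
\langle k_z,U(t)f\rangle=I_+\bigl((X-2tL_{u_0}-z)^{-1}f\bigr).
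\end{equation}
The dual form of \eqref{EF} needs no decay.

\begin{prop}\label{P:h}
Let $u_0\in C_b^\infty$ and $t\in\R$. There is a unitary operator $U(t)$ on $L^2_+$ with $L_{u(t)}=U(t)L_{u_0}U(t)^*$, such that $h_{t,z}:=U(t)^*k_z$ is the unique solution in $L^2_+$ of
\begin{equation}\label{h}
(x-\bar z-2tL_{u_0})h=1 .
\end{equation}
\end{prop}

\begin{proof}
By Lemma~\ref{L:energy}, a solution of \eqref{h} is unique and has norm $\|k_z\|_{L^2}$. If $u_0\in C_c^\infty$, we take $f=(X-2tL_{u_0}-z)\Pi g$ in \eqref{EF}, with $g$ a Schwartz function. As $I_+(\Pi g)=\int g$, this gives the weak form of \eqref{h}.

In general, approximate $u_0$ by smooth truncations $u_{0,n}$ that are bounded in $C_b^\infty$, and let $U_n$ be the corresponding unitaries. Every weak limit point of $U_n^*k_z$ solves \eqref{h}, so it has norm $\|k_z\|_{L^2}$. Hence $U_n^*k_z$ converges in norm, and $U_n^*$ converges strongly to an isometry $U(t)^*$.

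If $\widehat g\in C_c^\infty((0,\infty))$, then $XU_ng$ and $DU_ng$ are bounded in $L^2$, by \eqref{U} and Theorem~\ref{T:Wang}. So $U_ng$ is precompact. It follows that $U_n\to U(t)$ strongly too, and thus $U(t)$ is unitary. The conjugation of the Lax operators follows from strong resolvent convergence.
\end{proof}

\begin{prop}\label{P:growth}
Let $u_0\in C_b^\infty$. For all $k$ and all $\eps>0$,
\[
\sup_{1\leq\Im z\leq2}\|h_{t,z}\|_{H^k}+\|u(t)\|_{C^k}+\|\partial_tu(t)\|_{C^k}\lesssim_{k,\eps}\langle t\rangle^\eps .
\]
\end{prop}

\begin{proof}
We use the gauge $\Theta=\exp(i\int_0^xu_0)$, as in \cite{FR,Tao}. By \eqref{h},
\[
(x-\bar z-2tD)\bigl[\bar\Theta(h-k_z)\bigr]=2t\,\bar\Theta\bigl[\Pi_-(u_0h)+Dk_z-u_0k_z\bigr].
\]
As $h\in L^2_+$, the part of $u_0h$ at frequencies near $-2^j$ involves only frequencies of $u_0$ of size $\gtrsim2^j$. Hence $\|\Pi_-(u_0h)\|_{H^k}\lesssim\|u_0\|_{C^{k+1}}\|h\|_{L^2}$. The operators $\Theta$, $\bar\Theta$, and
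\[
(x-\bar z-2tD)^{-1}=e^{-itD^2}(x-\bar z)^{-1}e^{itD^2}
\]
are uniformly bounded on $H^k$. Thus $\|h\|_{H^k}\lesssim_k\langle t\rangle$ for every $k$. Interpolation with $\|h\|_{L^2}\lesssim1$ gives the bound on $h$. Since $\|L_{u(t)}^mk_z\|_{L^2}=\|L_{u_0}^mh\|_{L^2}$, the bound on $u$ follows from Lemma~\ref{L:recover}. The bound on $\partial_tu$ then follows from \eqref{BO}.
\end{proof}

In the rest of this section, $t\geq1$, $x_0\in\Z$, and
\begin{equation}\label{z}
|\Re z-x_0|\leq1,\qquad 1\leq y\leq2 .
\end{equation}
We write $h=h_{t,z}$ and introduce
\begin{equation}\label{var}
\hbar=\frac1{2t},\qquad\la=\frac{x-x_0}{2t},\qquad F=2th,\qquad W=1+2t\,\Pi_-(u_0h).
\end{equation}
We regard $F$ and $W$ as functions of $\la$. Then $F\in L^2_+$ and $W-1\in L^2_-$, both have norm $O(\hbar^{-1/2})$ in $L^2(d\la)$, and \eqref{h} becomes
\begin{equation}\label{F}
\bigl(\la+u_0+\hbar(x_0-\bar z)\bigr)F+i\hbar F'=W .
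\end{equation}
The distribution of $\la$ in the state $h$ is the probability measure $d\sigma=\frac{y\hbar}\pi|F|^2\,d\la$. It approximates the spectral measure at time $t$.

\begin{lemma}\label{L:compare}
Let $u_0\in C_b^\infty\cap L^p$ with $2<p<\infty$. Then, uniformly in $t$, $x_0$, and $z$,
\[
\Bigl|\int\phi\,d\sigma-\int\phi\,d\mu_{u(t),z}\Bigr|\lesssim t^{-1/p}\|\phi\|_{H^4}.
\]
\end{lemma}

\begin{proof}
By \eqref{ODE} and the Hausdorff--Young and H\"older inequalities,
\[
|\widehat h(\xi)|\leq\sqrt{2\pi}+2t\int_0^\xi|\widehat{u_0h}|\lesssim1+t\,\xi^{\frac12+\frac1p}.
\]
Put $L=L_{u_0}$. In view of \eqref{comm}, it follows that $\|[S_{\hbar s},L]h\|_{L^2}\lesssim\langle s\rangle^2t^{-1/p}$ for $s\geq0$. By \eqref{h} and \eqref{z}, we also have $\hbar(X-x_0)h=Lh+O_{L^2}(\hbar)$. Therefore
\[
\Bigl\|\frac d{ds}\,e^{isL}e^{i\hbar sx_0}S_{\hbar s}h\Bigr\|_{L^2}\lesssim\langle s\rangle^2t^{-1/p}.
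\]
Integrating in $s$, we obtain $e^{i\hbar sx_0}S_{\hbar s}h=e^{-isL}h+O_{L^2}(\langle s\rangle^3t^{-1/p})$. Pairing with $h$ shows that the integrals of $e^{-is\la}$ against the two measures differ by $O(\langle s\rangle^3t^{-1/p})$. The same holds for $s<0$ by complex conjugation, and Fourier inversion completes the proof.
\end{proof}

Motivated by \eqref{free}, we define
\[
\T(\phi)=\int\Bigl(\phi-\frac{\phi'}{2y}\Bigr)d\sigma .
\]

\begin{lemma}\label{L:flux}
Every real $\phi\in C_c^\infty(\R)$ satisfies
\[
\int\phi\,W\bar F\,d\la=i\pi\T(\phi)-\pi\T(H\phi).
\]
\end{lemma}

\begin{proof}
By \eqref{F}, we have $\Im(W\bar F)=\hbar y|F|^2+\frac\hbar2(|F|^2)'$. The functions $\Pi_-\phi$, $W-1$, and $\bar F$ lie in $L^2_-$, and the first is bounded. So $\int(\Pi_-\phi)W\bar F=0$, and conjugating, $\int(\Pi\phi)\bar WF=0$. Hence
\[
\int\phi W\bar F=2i\int(\Pi\phi)\Im(W\bar F)=2\pi i\,\T(\Pi\phi).\qedhere
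\]
\end{proof}

\section{Asymptotic profiles}\label{S:5}

Let $C_0\geq100$ be an absolute constant, to be fixed in the proof of Proposition~\ref{P:good}. Given $0<\gamma\leq\frac18$ and a large time $t$, we put
\[
\tau=t^{-\gamma},\qquad K=t^{\gamma/C_0},\qquad\ell=2t/K .
\]
For $x_0\in\Z$ and integers $4\leq j\leq K^2$, we consider the blocks
\[
B_j=x_0+[(j-3)\ell,(j+3)\ell].
\]
With $\la$ as in \eqref{var}, we also write $e_k=e^{ik\la}$ for $k\in\Z$.

\begin{defi}\label{D:good}
The index $j$ is \emph{good} for $(t,x_0)$ if there are an integer $0\leq d\leq\ell$ and a real function $V$, vanishing outside $J=B_j+d$, such that
\begin{equation}\label{good1}
\sup_J|u_0-V|\leq K^2/t
\end{equation}
and
\begin{equation}\label{good2}
\|V\|_{L^\infty}\leq\tau^2,\qquad |G_{kl}|\leq\tau^2\qtq{for all}|k|,|l|\leq K^3,
\end{equation}
where
\[
G_{kl}=\bigl\langle\Pi(e_kV),(X-2tL_V-x_0-i)^{-1}\Pi(e_lV)\bigr\rangle_{L^2(dx)} .
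\]
Otherwise $j$ is \emph{bad}.

Let $\mathcal N=\{\sqrt m:m=1,2,\dots\}$. We call $u_0\in C_b^\infty\cap L^p$, $2<p<\infty$, \emph{incoherent} if there are $\gamma$ and $n$ such that, for all large $t\in\mathcal N$ and all $x_0\in\Z$, at most $n$ indices are bad.
\end{defi}

\begin{theorem}\label{T:crit}
If $u_0$ is incoherent, then $u(t)$ resolves into solitons as $t\to+\infty$.
\end{theorem}

The proof occupies this section. We call a function of $\la$ \emph{$K$-smooth} if its $m$-th derivative is $O_m(K^m)$ for every $m\geq0$. Implicit constants may depend on $u_0$, $\gamma$, $n$, and on the constants in these bounds. They never depend on $t$, $x_0$, $j$, or on $z$ satisfying \eqref{z}. In expressions of the form $K^C$, the exponent $C$ is absolute and independent of $C_0$.

\subsection{Good blocks}

\begin{prop}\label{P:good}
Let $t$ be large and let $j$ be good. If $\chi$ is real, $K$-smooth, and supported in $[\frac{j-2}K,\frac{j+2}K]$, then
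\[
|\T(\la\chi^2)|\lesssim K^{-20}\qtq{and}\T\bigl(H(\la\chi^2)\bigr)\leq O(K^{-20}).
\]
\end{prop}

\begin{proof}
Unless indicated otherwise, norms, inner products, and Fourier transforms refer to the variable $\la$. Let $P$ be the projection onto frequencies $|\xi|\leq K^2$. Fix a real $K$-smooth function $\tilde\chi$, supported in $[\frac{j-3}K,\frac{j+3}K]$ and equal to one on the support of $\chi$. On its support, $K^{-1}\leq\la\leq2K$.

We will use the following observation. Let $f_+\in L^2_+$ and $f_-\in\C+L^2_-$ have norms $O(t^2)$. Let $\chi_1,\chi_2$ be $K$-smooth up to a factor $K^C$, with supports of length at most one. Then
\begin{equation}\label{low}
\langle\chi_1f_+,\chi_2f_-\rangle=\langle P\chi_1f_+,P\chi_2f_-\rangle+O(t^{-1}).
\end{equation}
Indeed, $\int_{|\xi|>K^2}|\widehat{\chi_i}|$ decays faster than any power of $t$. So $\chi_1f_+$ is negligible at frequencies below $-K^2$, and $\chi_2f_-$ is negligible at frequencies above $K^2$.

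\smallskip\noindent\emph{Step 1: The isolated block.} Fix $|\xi|\leq K^2$ and put
\[
\theta=e^{i\xi\la},\qquad\psi=2t\,(X-2tL_V-x_0-i)^{-1}\Pi(\theta V).
\]
Then there is a constant $\kappa$ such that
\begin{equation}\label{psi}
(\la+V-i\hbar)\psi+i\hbar\psi'=\theta V+Y,\qtq{where}Y=\kappa+\Pi_-\bigl(V(\psi-\theta)\bigr).
\end{equation}
Suppose that $\|\partial^m\vartheta\|_{L^\infty}\lesssim_mK^{2m}$ for all $m$. After a cutoff at unit scale, we may write $\vartheta=\sum c_ke_k$ on $J$, with $|c_k|\lesssim_m(1+|k|/K^2)^{-m}$. The same applies to $\theta$. We use \eqref{good2} when $|k|,|l|\leq K^3$, and the trivial bound $|G_{kl}|\leq\|V\|^2_{L^2(dx)}\lesssim t$ otherwise. This gives
\begin{equation}\label{moment}
\Bigl|\int\bar\vartheta\,V\psi\,d\la\Bigr|\lesssim K^4\tau^2 .
\end{equation}
Taking $\vartheta=\theta$ and applying Lemma~\ref{L:energy}, we obtain
\begin{equation}\label{psinorm}
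\hbar\|\psi\|_{L^2}^2+\pi|\kappa|^2\lesssim K^4\tau^2 .
\end{equation}

Now let $\phi=e^{-i\xi'\la}\tilde\chi/\la$ with $|\xi'|\leq K^2$. By \eqref{psi},
\begin{align*}
\int\phi Y&=\kappa\int\phi+\int(\Pi\phi)V(\psi-\theta),\\
\int\phi\,\la\psi&=\int\phi Y-\int\phi V(\psi-\theta)+i\hbar\int(\phi+\phi')\psi .
\end{align*}
Estimate \eqref{moment} applies to the conjugates of $K^{-3}\phi$ and $K^{-3}\Pi\phi$. Together with \eqref{psinorm} and $\|V\|_{L^\infty}\leq\tau^2$, this shows that both lines are $O(K^C\tau)$. Hence
\begin{equation}\label{small}
\|P(\tilde\chi Y/\la)\|_{L^2}+\|P(\tilde\chi\psi)\|_{L^2}\lesssim K^C\tau .
\end{equation}

\smallskip\noindent\emph{Step 2: Comparison with the full solution.} On $J$, which contains the support of $\chi$, equation \eqref{F} and the bound \eqref{good1} give
\begin{equation}\label{FJ}
(\la+V+\hbar b)F+i\hbar F'=W\qtq{with}|b|\lesssim K^2 .
\end{equation}
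Let $M=\|P(\chi W)\|_{L^2}$ and $\mathcal E=\|P(\chi VF)\|_{L^2}$. Since $\hbar\|F\|_{L^2}\lesssim\hbar^{1/2}\leq\tau$, we deduce that
\begin{equation}\label{FW}
\|P(\la\chi F)-P(\chi W)\|_{L^2}\leq\mathcal E+O(K^2\tau).
\end{equation}
Combining \eqref{psi} and \eqref{FJ} yields the Wronskian identity
\[
i\hbar(\psi\bar F)'=\theta V\bar F+Y\bar F-\psi\bar W+\hbar(i+\bar b)\psi\bar F\qtq{on}J .
\]
We integrate this against $\chi$ and use \eqref{psinorm} to get
\[
\langle\chi VF,\theta\rangle=\langle\chi W,\tilde\chi\psi\rangle-\langle\la\chi F,\tilde\chi Y/\la\rangle+O(K^C\tau).
\]
Observation \eqref{low} applies to both inner products on the right. By \eqref{small} and \eqref{FW}, the left-hand side is therefore $O(K^C\tau(1+M+\mathcal E))$. As this holds for all $|\xi|\leq K^2$, we find that $\mathcal E\lesssim K^C\tau(1+M+\mathcal E)$. Recall that $\tau=K^{-C_0}$. So if $C_0$ is large, we may absorb the last term:
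\begin{equation}\label{E}
\mathcal E\lesssim K^C\tau(1+M).
\end{equation}

\smallskip\noindent\emph{Step 3: Positivity.} By \eqref{low}, \eqref{FW}, and \eqref{E},
\[
\int\la\chi^2W\bar F\,d\la=\langle\la\chi F,\chi W\rangle=M^2+O\bigl(K^C\tau(1+M^2)\bigr).
\]
The left-hand side is $O(K^C)$ by Lemma~\ref{L:flux}, because $\sigma$ is a probability measure. For $C_0$ large, it follows first that $M\lesssim K^C$, and then that the error term is $O(K^{-20})$. Taking imaginary and real parts in Lemma~\ref{L:flux} proves the two claims.
\end{proof}

\subsection{Bad blocks}

From now on, $u_0$ is incoherent. We know nothing about the bad blocks except their number. Near them, $\sigma$ might concentrate, or its density might jump. The inequality in Proposition~\ref{P:good} excludes both.

\begin{prop}\label{P:all}
There exists $c>0$ such that, for all large $t\in\mathcal N$ and all $z$ with $1\leq y\leq2$,
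\[
\Bigl|\int\Bigl(\phi-\frac{\phi'}{2y}\Bigr)d\mu_{u(t),z}\Bigr|\lesssim t^{-c}.
\]
This holds uniformly for $\phi$ supported in $[t^{-c},t^c]$ and lying in a fixed bounded subset of $C_b^\infty$.
\end{prop}

\begin{proof}
Choose $x_0\in\Z$ so that \eqref{z} holds. Let $E$ consist of $0$, $K$, and the points $j/K$ with $j$ bad. Put $\delta=10/K$.

Let $j$ be good. A real $K$-smooth function supported in $[\frac{j-1}K,\frac{j+1}K]$ can be written as $K\la\chi_1\chi_2$, with $\chi_1,\chi_2$ as in Proposition~\ref{P:good}. So polarization and a partition of unity give
\begin{equation}\label{a}
|\T(\phi)|\lesssim K^{-17}
\end{equation}
for every $K$-smooth $\phi$ supported in $\{\la\in[0,K]:\dist(\la,E)\geq\delta\}$. By normalizing $\la\chi^2$, we also obtain for each good $j$ a function $\phi_j\geq0$, supported in $[\frac{j-1}K,\frac{j+1}K]$, such that
\begin{equation}\label{b}
\int\phi_j=1,\qquad K^{-1}H\phi_j\text{ is $K$-smooth},\qquad\T(H\phi_j)\leq1 .
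\end{equation}

Put $\delta_i=\delta^{8^{-i}}$ and $m=(n+2)^2$. For some $0\leq i\leq m$, no distance between points of $E$ lies in $(\delta_i,\delta_{i+1}]$. We write $R=\delta_{i+1}$ and $r=\delta_i=R^8$. Let $E'\ni0$ be a maximal subset of $E$ whose points are more than $R$ apart. Every point of $E$ is then within $r$ of $E'$. For $e\in E'$, let $0\leq\zeta_e\leq1$ be a cutoff at scale $r$, equal to one where $|\la-e|\leq3r$ and to zero where $|\la-e|\geq4r$.

Fix $e\in E'$ with $0<e\leq K-1$. Then \eqref{a} applies in the region $2r\leq|\la-e|\leq R/2$. We first claim that
\begin{equation}\label{collar}
\sigma\bigl(\{3r\leq|\la-e|\leq4r\}\bigr)\lesssim r/R=R^7 .
\end{equation}
Take a $K$-smooth $\phi$ supported in $[e+2r,e+R/2]$ that increases from $0$ to $1$ on $[e+2r,e+5r]$. We require $\phi'\gtrsim1/r$ on $[e+3r,e+4r]$ and $|\phi'|\lesssim1/R$ beyond $e+5r$. Applying \eqref{a} to $e^{2y(\la-e)}\phi$ gives $\int e^{2y(\la-e)}\phi'\,d\sigma=O(K^{-17})$. This proves \eqref{collar} to the right of $e$. The left side is treated in the same way.

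By \eqref{collar}, every $C^1$ function $g$ satisfies
\begin{equation}\label{expand}
\T(\zeta_eg)=g(e)\T(\zeta_e)-\frac1{2y}\int\zeta_eg'\,d\sigma+O\Bigl(R^7\sup_{|\la-e|\leq4r}|g'|\Bigr).
\end{equation}
Now choose $j$ with $j/K$ within $1/K$ of $e\pm R^4$. This index is good. Put $g=\pi H\phi_j$. On the support of $\zeta_e$ we have $g(\la)=\int\frac{\phi_j(s)}{\la-s}\,ds$, and so
\[
\mp g\approx R^{-4}\qtq{and}-g'\approx R^{-8}.
\]
We select the sign for which $g(e)\T(\zeta_e)\geq0$.

Let $\omega$ be a cutoff at scale $R$, equal to one where $|\la-e|\leq R/4$ and to zero where $|\la-e|\geq R/2$. Then $\T(g)\leq\pi$ by \eqref{b}, and $\T((\omega-\zeta_e)g)=O(K^{-16})$ by \eqref{a}. Moreover, $|\T((1-\omega)g)|\lesssim\|(1-\omega)g\|_{C^1}\lesssim R^{-2}$. Thus $\T(\zeta_eg)\leq O(R^{-2})$. Both main terms in \eqref{expand} are nonnegative, so
\[
R^{-4}|\T(\zeta_e)|+R^{-8}\int\zeta_e\,d\sigma\lesssim R^{-2}.
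\]
Using \eqref{expand} once more, we obtain $|\T(\zeta_e\phi)|\lesssim R^2\|\phi\|_{C^1}$ for every $\phi$.

Finally, let $\phi$ lie in a bounded subset of $C_b^\infty$ and be supported in $[\delta_{m+1},K/2]$. Then $\zeta_e\phi=0$ for $e=0$ and for $e>K-1$, while \eqref{a} applies to $(1-\sum_{e\in E'}\zeta_e)\phi$. Hence $|\T(\phi)|\lesssim\delta_{m+1}^2+K^{-17}$. As $\delta_{m+1}$ is comparable to a fixed negative power of $t$, Lemma~\ref{L:compare} gives the proposition for $c$ small.
\end{proof}

\begin{corollary}\label{C:bdd}
The orbit $\{u(t):t\geq0\}$ is bounded in $C_b^\infty$.
\end{corollary}

\begin{proof}
Let $m\geq2$, let $t\in\mathcal N$ be large, and let $y=1$. Write $\mu=\mu_{u(t),z}$ and $\Lambda=t^{c/(2m)}$. Let $\omega$ be smooth and nonincreasing, equal to one on $(-\infty,1]$ and to zero on $[2,\infty)$. Put $\phi(\la)=\la^m(1-\omega(\la))\,\omega(\la/\Lambda)$. Then
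\[
\phi-\tfrac12\phi'\geq\tfrac12\la^m1_{[0,\Lambda]}-O_m(1),
\]
and Proposition~\ref{P:all} applies to $\Lambda^{-m}\phi$. Thus $\int_{[0,\Lambda]}\la^m\,d\mu\lesssim_m1$. By Proposition~\ref{P:growth}, we also have
\[
\int_{(\Lambda,\infty)}\la^m\,d\mu\leq\Lambda^{-1}\int|\la|^{m+1}\,d\mu\lesssim_m1 .
\]
As $\mu$ is supported in $[-\|u_0\|_{L^\infty},\infty)$, all its moments are uniformly bounded. Lemma~\ref{L:recover} now gives the claim for large $t\in\mathcal N$. The gaps in $\mathcal N$ have length $O(1/t)$, so Proposition~\ref{P:growth} covers the remaining times.
\end{proof}

\subsection{The limit profiles}

Let $f_j$ be a normalized eigenfunction of $L_{u_0}$ with eigenvalue $\la_j<0$. Then $U(t)f_j$ is a normalized eigenfunction of $L_{u(t)}$. By Corollary~\ref{C:bdd}, it is bounded in $H^1$ for $t\geq0$. We define $x_j(t)$ to be a point at which $|U(t)f_j|$ is maximal.

\begin{prop}\label{P:profile}
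Let $t_n\to+\infty$ and $a_n\in\R$. Put $v_n=u(t_n,a_n+\cdot)$ and $f_j^n=(U(t_n)f_j)(a_n+\cdot)$. Along a subsequence, one of the following holds:\\
{\upshape(i)} $v_n\to0$ in $C^\infty_{\rm loc}$, and $f_j^n\rightharpoonup0$ for every $j$.\\
{\upshape(ii)} For some $k$ and some $c\in\R$, we have $v_n\to Q_{\la_k}(\cdot-c)$ in $C^\infty_{\rm loc}$, $f_j^n\rightharpoonup0$ for $j\neq k$, $a_n/t_n\to-2\la_k$, and $x_k(t_n)-a_n\to c$.
\end{prop}

\begin{proof}
By Corollary~\ref{C:bdd}, we may assume that $v_n\to v\in C_b^\infty$ in $C^\infty_{\rm loc}$, and that $-a_n/(2t_n)\to\la_*\in[-\infty,\infty]$. By Proposition~\ref{P:growth}, the limit $v$ is unchanged if we replace $t_n$ by the nearest point of $\mathcal N$. So Proposition~\ref{P:all} and strong resolvent convergence show that $v$ satisfies \eqref{free}.

For the negative spectrum, we use a dual form of an argument from \cite{BKV,GGM}. Fix $z\in\C_+$ and put $h_n=h_{t_n,z+a_n}$. Testing \eqref{h} against $g$ with $\widehat g\in C_c^\infty((0,\infty))$ gives
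\[
\bigl\langle(L_{u_0}+\tfrac{a_n}{2t_n})g,h_n\bigr\rangle=\tfrac1{2t_n}\langle(x-z)g,h_n\rangle\longrightarrow0 .
\]
Such $g$ are dense in $H^1_+$. So every weak limit point of $h_n$ vanishes if $\la_*$ is infinite, and lies in the kernel of $L_{u_0}-\la_*$ otherwise. Since $\langle k_z,f_j^n\rangle=\langle h_n,f_j\rangle$, we conclude that $f_j^n\rightharpoonup0$ unless $\la_j=\la_*$.

If $\la_*=\la_k$ is a negative eigenvalue, we pass to a subsequence along which $f_k^n\rightharpoonup f$. Otherwise we put $f=0$. For $\phi\in C_c((-\infty,0))$, the finite sums
\[
\phi(L_{v_n})=\sum_j\phi(\la_j)\langle f_j^n,\cdot\,\rangle f_j^n
\]
converge strongly to $\phi(L_v)$. It follows that the negative spectral projection of $L_v$ is $\langle f,\cdot\,\rangle f$, and so Theorem~\ref{T:rigid} applies.

If $f=0$, then $v=0$ and (i) holds. Otherwise $\|f\|_{L^2}=1$ and $L_vf=\la_kf$, so $v=Q_{\la_k}(\cdot-c)$ for some $c$. In this case $f_k^n\to f$ in $L^2$, and by the $H^1$ bound, also uniformly. As $|f|$ has a unique maximum at $c$ and vanishes at infinity, $x_k(t_n)-a_n\to c$.
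\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:crit}]
Fix $j$. Arguing by contradiction with Proposition~\ref{P:profile}, we see that for large $t$ the set $\{x:u(t,x)\geq|\la_j|/2\}$ lies within a bounded distance of the finitely many points $x_k(t)$ with $8|\la_k|\geq|\la_j|$. So this set has bounded measure. As $D\geq0$ on $L^2_+$,
\[
|\la_j|\leq\int u(t)\,|U(t)f_j|^2\,dx\leq\tfrac12|\la_j|+C_j\|U(t)f_j\|_{L^\infty}^2 .
\]
Thus $|U(t)f_j|$ is bounded away from zero at $x_j(t)$. If we apply Proposition~\ref{P:profile} with $a_n=x_j(t_n)$, then no subsequence of $f_j^n$ tends weakly to zero. So (ii) holds with $k=j$ and $c=0$. Since $t_n$ was arbitrary,
\begin{equation}\label{each}
x_j(t)=-2\la_jt+o(t)\qtq{and}u(t,x_j(t)+\cdot)\to Q_{\la_j}\ \text{ in }C^\infty_{\rm loc}.
\end{equation}
In particular, the centers separate from one another.

It remains to bound the remainder in \eqref{res} along an arbitrary sequence $(t_n,a_n)$ with $t_n\to+\infty$. We may pass to subsequences. If $a_n-x_j(t_n)$ is bounded for some $j\leq N$, the remainder tends to zero by \eqref{each}. Otherwise $|a_n-x_j(t_n)|\to\infty$ for all $j\leq N$, and the sum in \eqref{res} tends to zero. Proposition~\ref{P:profile} then gives either (i), or (ii) with $k>N$. In both cases $\lim|u(t_n,a_n)|\leq4|\la_{N+1}|$.
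\end{proof}

\section{Almost sure soliton resolution}\label{S:6}

The symmetry $u(t,x)\mapsto u(-t,-x)$ of \eqref{BO} allows us to treat $t\to+\infty$ only. By Theorem~\ref{T:crit}, it suffices to prove incoherence. We take $\gamma=\alpha/4$, so that $\tau^4=t^{-\alpha}$.

\begin{proof}[Proof of Theorem~\ref{T:random}]
By the Borel--Cantelli lemma, almost surely $|\partial^k\eta|\lesssim_k\langle x\rangle^{\alpha/2}$ for every $k$. Hence $u_0\in C_b^\infty\cap L^p$ for $p>2/\alpha$.

Fix a large $t$ and $x_0\in\Z$. All but at most $27$ indices satisfy $\dist(B_j,0)\geq10\ell$, and we consider only these. We will use $V=1_{B_j+d}\langle x\rangle^{-\alpha}\eta$. Since $|w|\lesssim K/t$ on $B_j+d$, condition \eqref{good1} holds once $t$ is large, depending on $w$. Condition \eqref{good2} does not involve $w$. We claim that for a suitable nonrandom $d=d(t,x_0,j)$,
\begin{equation}\label{one}
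\PP\bigl(\text{\eqref{good2} fails}\bigr)\leq\tau^2 .
\end{equation}

To see this, we translate by $d$ and use stationarity. The law of $|G_{kl}|$ is then that of
\[
\bigl|\langle\Pi(e_kV_d),\mathcal R(d)\Pi(e_lV_d)\rangle\bigr|,
\]
where
\[
V_d=1_{B_j}\langle x+d\rangle^{-\alpha}\eta\qtq{and}\mathcal R(d)=(X-2tD+2tT_{V_d}+d-x_0-i)^{-1}.
\]
Outside an event of probability $O(t^{-10})$ we have $\sup_{B_j}|\eta|\leq K$, which we now assume. The function $d\mapsto V_d$ extends holomorphically to a neighborhood of the disk $|d|\leq4\ell$. On this disk,
\[
|V_d|\lesssim K\ell^{-\alpha}\ll\tau^2\qtq{and}|\Im 2tV_d|\leq O(K^2\ell^{-\alpha})\,|\Im d|\leq\tfrac12|\Im d| .
\]
By \eqref{diss}, for any fixed $f\in L^2_+$ the function $m(d)=\langle f,\mathcal R(d)f\rangle$ satisfies both hypotheses of Lemma~\ref{L:Kol}, and $|m(-i\ell)|\leq2\ell^{-1}\|f\|_{L^2}^2$. By polarization,
\begin{equation}\label{avg}
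\frac1\ell\sum_{0\leq d\leq\ell}|\langle\tilde f,\mathcal R(d)f\rangle|^{1/2}\lesssim\bigl(\ell^{-1}\|\tilde f\|_{L^2}\|f\|_{L^2}\bigr)^{1/2}.
\end{equation}
Cauchy's estimates give $V_d=\sum_{q\geq0}(\frac d{4\ell})^qV^{(q)}$, with $\|V^{(q)}\|_{L^2}\lesssim K\ell^{\frac12-\alpha}$. Applying \eqref{avg} term by term, we obtain
\[
\frac1\ell\sum_{0\leq d\leq\ell}\bigl|\langle\Pi(e_kV_d),\mathcal R(d)\Pi(e_lV_d)\rangle\bigr|^{1/2}\lesssim K\ell^{-\alpha}\leq K^2\tau^4 .
\]
There are $O(K^6)$ pairs $(k,l)$. So by Markov's inequality, the average over $d$ of the probability in \eqref{one} is $O(K^8\tau^3)$. This proves the claim.

The event in \eqref{one} is determined by $\eta$ on $B_j+d$. If two indices differ by at least $8$, the corresponding intervals are at least $\ell$ apart. By mixing, the probability that \eqref{good2} fails for $m$ given indices with this separation is $O_m(\tau^{2m})$. Hence the probability that it fails for more than $8m$ indices is
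\[
O_m(K^{2m}\tau^{2m})=O_m(\tau^m).
\]
For $m$ large, this is summable over $t\in\mathcal N$ and $|x_0|\leq t^{4/\alpha}$, and the Borel--Cantelli lemma applies.

If $|x_0|>t^{4/\alpha}$, then $|\langle x\rangle^{-\alpha}\eta|\lesssim t^{-2}$ on every block. As $|G_{kl}|\leq\|V\|_{L^2}^2$, all indices are good for large $t$. Thus, almost surely, $u_0$ is incoherent with $n=8m+27$ for every $w$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:dich}{\upshape(i)}]
Let $\mathcal G$ be the set of $u_0\in\X_\alpha$ such that $u_0(x)$ and $u_0(-x)$ are both incoherent, with the choices $\gamma=\alpha/4$, $d=0$, and $V$ the restriction of the data to $B_j$. Each $G_{kl}$ depends continuously on $u_0$, so $\mathcal G$ is a Borel set.

Fix an even $\phi\in C_c^\infty((-6,6))$ that equals one on $[-5,5]$. Let $I$ range over the dyadic intervals with $|I|\geq1$ and $\dist(I,0)\geq20|I|$, and let $c_I$ be the center of $I$. With $s_I$ independent and uniformly distributed on $[-1,1]$, put
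\[
\rho(x)=\sum_Is_I\,a_I\,\phi\Bigl(\frac{x-c_I}{|I|}\Bigr),\qquad a_I=\dist(I,0)^{-5\alpha/4}.
\]
We have $|\partial^k\rho|\lesssim_k\langle x\rangle^{-5\alpha/4}\log(2+|x|)$, so the law of $\rho$ is compactly supported in $\X_\alpha$. It is also invariant under reflection. It suffices to show that for each $w\in\X_\alpha$, the function $u_0=w+\rho$ is almost surely incoherent, with the choices above.

All but $O(1)$ indices satisfy $r:=\dist(B_j,0)\geq100\ell$. For such $j$, let $I$ be a dyadic interval that contains the center of $B_j$ and has $\ell\leq|I|<2\ell$. It occurs in the sum, with $a_I\approx r^{-5\alpha/4}$. Its bump function equals one on $B_j$ and vanishes on $B_{j'}$ whenever $|j-j'|\geq20$.

We condition on all the variables except $s=s_I$. Then $V=V_0+sa_I1_{B_j}$, and both terms are $O(r^{-\alpha})\ll\tau^2$. For $f\in L^2$ supported in $B_j$, consider
\[
m(s)=\bigl\langle\Pi f,(X-2tL_V-x_0-i)^{-1}\Pi f\bigr\rangle .
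\]
By \eqref{diss}, this is holomorphic near the closed lower half-plane, with $\Im m\geq0$. The second inequality in \eqref{diss} and Cauchy--Schwarz give $|m(-i)|\leq\|f\|_{L^2}^2/(2ta_I)$. We apply Lemma~\ref{L:Kol} at unit scale and polarize, using the functions $e_kV_0$ and $a_Ie_k1_{B_j}$. This yields
\[
\int_{-1}^1|G_{kl}|^{1/2}\,ds\lesssim\Bigl(\frac{\ell\,r^{-2\alpha}}{t\,a_I}\Bigr)^{1/2}\lesssim r^{-3\alpha/8}\lesssim K\tau^{3/2}.
\]
So the conditional probability that \eqref{good2} fails is $O(K^7\tau^{1/2})$.

For $m$ indices that are separated by at least $20$, these events are independent once we condition on all but the $m$ chosen variables. Hence \eqref{good2} fails for more than $20m$ of our indices with probability $O_m((K^9\tau^{1/2})^m)=O_m(\tau^{m/4})$. We conclude as in the previous proof.
\end{proof}

\section{Generic refocusing}\label{S:7}

\begin{prop}\label{P:focus}
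There is an absolute constant $a>0$, and there are real functions $p_t\in C_c^\infty$, with the following properties. First, $p_t\to0$ in $\X_\alpha$ as $t\to+\infty$, for every $\alpha<\frac12$. Second, if $w\in C_c^\infty$ is real and $\|w\|_{L^2}\leq a^2$, then for all large $t$ the solution with initial data $u_0=w+p_t$ satisfies $\|u(t)\|_{L^\infty}\geq a$.
\end{prop}

\begin{proof}
Put $z=2t+i$ and $\la=(x-2t)/(2t)$, and write
\[
A=x-z-2tD=2t\la-i+i\partial_\la .
\]
Fix a smooth function $\beta$ that equals $\sqrt\pi\,e^{i\pi/4}e^\la$ for $\la\leq1$ and vanishes for $\la\geq2$. Then $b=i(\beta'-\beta)$ is supported in $[1,2]$. For $0<a<1$ we define
\[
g_0=at^{-1/2}\beta(\la)e^{it\la^2},\qquad q=Ag_0=at^{-1/2}b(\la)e^{it\la^2},\qquad p_t=q+\bar q .
\]
The function $p_t$ is supported where $4t\leq x\leq6t$, and all its $x$-derivatives are $O(t^{-1/2})$. This proves the first property. Note also that $\|u_0\|_{L^2}\lesssim a$ and that, by nonstationary phase, $\Pi u_0=\Pi q+O_{L^2}(a^2)+o(1)$ as $t\to\infty$.

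We now construct an approximation to the vector $(X-2tL_{u_0}-z)^{-1}\Pi u_0$. Every Schwartz function $g$ satisfies
\begin{equation}\label{test}
(X-2tL_{u_0}-z)\Pi g=\Pi\bigl(Ag+2tu_0\Pi g\bigr)\qtq{and}I_+(\Pi g)=\int g\,dx .
\end{equation}
We have $\widehat{g_0}(\xi)=ae^{-2it\xi-it\xi^2}\beta_t(\xi)$, where $\beta_t=\sqrt{2t/\pi}\,\beta*e^{it(\cdot)^2}$ is bounded in the Schwartz class for $t\geq1$. One integration by parts in $\xi$ therefore gives
\[
|\Pi_-g_0|\lesssim a/t\ \text{ where }\la\geq1,\qquad|\Pi g_0|\lesssim a/t\ \text{ where }\la\leq-\tfrac12 .
\]
For large $t$, the function $w$ is supported in the second region. Hence
\[
2tu_0\Pi g_0=2tp_tg_0+O_{L^2}(a^2)=2a^2\bigl(b\beta e^{2it\la^2}+\bar b\beta\bigr)+O_{L^2}(a^2).
\]
We cancel the main term with the corrector
\[
g_1=\frac{a^2}{t\la}\bigl(b\beta e^{2it\la^2}-\bar b\beta\bigr),\qtq{for which}Ag_1=-2tp_tg_0+O_{L^2}(t^{-1/2}).
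\]
We have $\|\Pi g_1\|_{L^\infty}\lesssim a^2/t$, by nonstationary phase for the first summand and by scaling for the second. So \eqref{test} yields
\[
\bigl\|(X-2tL_{u_0}-z)\Pi(g_0+g_1)-\Pi u_0\bigr\|_{L^2}\lesssim a^2+o(1).
\]
Moreover, $\int g_1\,dx=O(a^2)$, while $\int g_0\,dx\to2\pi ia$ by stationary phase. Thus \eqref{U} and \eqref{EF} give
\[
[\Pi u(t)](z)=a+O(a^2)+o(1),
\]
with an absolute implicit constant. Twice the real part of the left-hand side is a Poisson average of $u(t)$. So the second property holds if $a$ is small.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:dich}{\upshape(ii)}]
By Theorem~\ref{T:Wang}, the sets
\[
\mathcal O_N=\bigl\{u_0\in\X_\alpha:\ \|u(t)\|_{L^\infty}>N\text{ for some }t>N\bigr\}
\]
are open. To show that they are dense, it suffices to approximate a given real $w\in C_c^\infty$. Choose $\Lambda>N/a$ so large that $w_\Lambda(x)=\Lambda^{-1}w(x/\Lambda)$ has $L^2$ norm at most $a^2$. We apply Proposition~\ref{P:focus} to $w_\Lambda$ and use the symmetry $u\mapsto\Lambda u(\Lambda^2t,\Lambda x)$. For large $t$, the solution with initial data $w+\Lambda p_t(\Lambda\,\cdot)$ then has supremum norm at least $a\Lambda>N$ at time $t/\Lambda^2>N$. These data converge to $w$ in $\X_\alpha$ as $t\to\infty$.

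By Baire's theorem, $\bigcap_N\mathcal O_N$ is a dense $G_\delta$ set. Intersecting it with its reflection covers both time directions.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AM} M.~Aizenman and S.~Molchanov, \emph{Localization at large disorder and at extreme energies: an elementary derivation}, Comm. Math. Phys. \textbf{157} (1993), 245--278.

\bibitem{BKV25} R.~Badreddine, R.~Killip, and M.~Vi\c{s}an, \emph{Orbital stability of Benjamin--Ono multisolitons}, Preprint arXiv:2509.14153.

\bibitem{BKV} R.~Badreddine, R.~Killip, and M.~Vi\c{s}an, \emph{Asymptotic stability of Benjamin--Ono multisolitons in $L^2(\R)$}, Preprint arXiv:2606.12951.

\bibitem{Benjamin} T.~B. Benjamin, \emph{Internal waves of permanent form in fluids of great depth}, J. Fluid Mech. \textbf{29} (1967), 559--592.

\bibitem{BS} J.~L. Bona and J.-C. Saut, \emph{Dispersive blowup of solutions of generalized Korteweg--de Vries equations}, J. Differential Equations \textbf{103} (1993), 3--57.

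\bibitem{Christensen} J.~P.~R. Christensen, \emph{On sets of Haar measure zero in abelian Polish groups}, Israel J. Math. \textbf{13} (1972), 255--260.

\bibitem{DA} R.~E. Davis and A.~Acrivos, \emph{Solitary internal waves in deep water}, J. Fluid Mech. \textbf{29} (1967), 593--607.

\bibitem{vDK} H.~von Dreifus and A.~Klein, \emph{A new proof of localization in the Anderson tight binding model}, Comm. Math. Phys. \textbf{124} (1989), 285--299.

\bibitem{FR} R.~L. Frank and L.~Read, \emph{Direct and inverse scattering for the Benjamin--Ono equation}, Preprint arXiv:2612.41256.

\bibitem{GG} L.~Gassot and P.~G\'erard, \emph{Infinite-order multisoliton solutions to the Benjamin--Ono equation and soliton resolution}, Preprint arXiv:2603.15419.

\bibitem{GGM} L.~Gassot, P.~G\'erard, and P.~D. Miller, \emph{A proof of the soliton resolution conjecture for the Benjamin--Ono equation}, Preprint arXiv:2601.10488.

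\bibitem{Gerard} P.~G\'erard, \emph{An explicit formula for the Benjamin--Ono equation}, Tunis. J. Math. \textbf{5} (2023), 593--603.

\bibitem{HSY} B.~R. Hunt, T.~Sauer, and J.~A. Yorke, \emph{Prevalence: a translation-invariant ``almost every'' on infinite-dimensional spaces}, Bull. Amer. Math. Soc. \textbf{27} (1992), 217--238.

\bibitem{KM} C.~E. Kenig and Y.~Martel, \emph{Asymptotic stability of solitons for the Benjamin--Ono equation}, Rev. Mat. Iberoam. \textbf{25} (2009), 909--970.

\bibitem{KLS} A.~Kiselev, Y.~Last, and B.~Simon, \emph{Modified Pr\"ufer and EFGP transforms and the spectral analysis of one-dimensional Schr\"odinger operators}, Comm. Math. Phys. \textbf{194} (1998), 1--45.

\bibitem{KU} S.~Kotani and N.~Ushiroya, \emph{One-dimensional Schr\"odinger operators with random decaying potentials}, Comm. Math. Phys. \textbf{115} (1988), 247--266.

\bibitem{Ono} H.~Ono, \emph{Algebraic solitary waves in stratified fluids}, J. Phys. Soc. Japan \textbf{39} (1975), 1082--1091.

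\bibitem{PT} H.-Y. Pan and S.-F. Tian, \emph{Soliton resolution conjecture for the Benjamin--Ono equation in the sharp well-posedness space}, Preprint arXiv:2605.25327.

\bibitem{Remling} C.~Remling, \emph{The absolutely continuous spectrum of Jacobi matrices}, Ann. of Math. \textbf{174} (2011), 125--171.

\bibitem{SW} B.~Simon and T.~Wolff, \emph{Singular continuous spectrum under rank one perturbations and localization for random Hamiltonians}, Comm. Pure Appl. Math. \textbf{39} (1986), 75--90.

\bibitem{Sun} R.~Sun, \emph{Complete integrability of the Benjamin--Ono equation on the multi-soliton manifolds}, Comm. Math. Phys. \textbf{383} (2021), 1051--1092.

\bibitem{Tao} T.~Tao, \emph{Global well-posedness of the Benjamin--Ono equation in $H^1(\R)$}, J. Hyperbolic Differ. Equ. \textbf{1} (2004), 27--49.

\bibitem{Wang} Y.~Wang, \emph{Global well-posedness of the Benjamin--Ono equation with non-decaying initial data}, Preprint arXiv:2612.39474.

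\bibitem{Wu} Y.~Wu, \emph{Simplicity and finiteness of discrete spectrum of the Benjamin--Ono scattering operator}, SIAM J. Math. Anal. \textbf{48} (2016), 1348--1367.

\end{thebibliography}

\end{document}
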